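\documentclass[11pt, reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\HH}{\mathcal H}
\newcommand{\GG}{\mathcal G}
\newcommand{\TT}{\mathcal T}
\newcommand{\BB}{\mathcal B}
\DeclareMathOperator{\osc}{osc}

\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\numberwithin{equation}{section}

\title[Universality via matrix products]
{Finite range exclusion with open boundaries:\\ universality via matrix products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study asymmetric exclusion processes on $N$ sites between two particle reservoirs. For nearest neighbour jumps the stationary measure is a matrix product, and the limit laws of its density fluctuations are known. It has been conjectured that these laws do not depend on the microscopic dynamics. In this paper we prove this in the critical window around the triple point for every irreducible jump kernel of finite range and nonzero drift, although no formula for the stationary measure is available. We also show that, on the time scale $N^{3/2}$, the height function has asymptotically the same law as for the totally asymmetric nearest neighbour process. For kernels that decrease with the jump length we obtain, inside the maximal current phase, the Brownian excursion law of Derrida, Enaud and Lebowitz in the bulk and the universal correction $3/(8N)$ to the current. The proof traps a modified dynamics between two matrix product states and then removes the modification by analytic continuation.
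\end{abstract}

\maketitle

{\footnotesize {\bf MSC classification:} Primary 60K35; Secondary 60F17, 82C22.}

\section{Introduction}

A system that carries a current between two reservoirs develops correlations over macroscopic distances. Most of what is known about these correlations in asymmetric systems comes from a few models whose stationary measure can be written as a matrix product, following Derrida \emph{et al.}~\cite{DEHP}. For example, Gonz\'alez Duhart, M\"orters and Zimmer~\cite{GMZ} use such a representation to find the rate function for the density of the semi-infinite totally asymmetric exclusion process (TASEP). In the maximal current phase its curvature jumps by a factor two at the typical density, a sign of non-Gaussian fluctuations. The interest of such calculations lies in the belief that they describe a whole class of systems. The aim of the present paper is to prove this, at the level of fluctuations, for systems that have no known exact solution.
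\medskip

We consider particles on the sites $1,\dots,N$, with at most one particle per site. A particle attempts a jump of size $k$ at rate $p(k)$, and the attempt succeeds if the target is vacant. The sites to the left and right of the interval act as reservoirs with densities $a$ and $b$. The kernel $p$ has finite range and positive mean, and is otherwise arbitrary up to irreducibility. At the level of the law of large numbers the phase diagram does not depend on $p$, see Liggett~\cite{L} and Bahadoran~\cite{B}. It consists of a low density, a high density and a maximal current phase. The last one is the region $a>\frac12>b$, and all three meet at the triple point $a=b=\frac12$.
\medskip

For nearest neighbour jumps the fluctuations are well understood. Derrida, Enaud and Lebowitz~\cite{DEL} found that in the maximal current phase of the TASEP they are the sum of a Brownian motion and a Brownian excursion, and Bryc and Wang~\cite{BW} extended this to partial asymmetry. Within distance $N^{-1/2}$ of the triple point there is a two-parameter family of limit laws, identified by Barraquand and Le Doussal~\cite{BLD} and derived from the particle system by Bryc, Wang and Weso{\l}owski~\cite{BWW}, see also~\cite{BZ}. Sharp approximations have recently been given by Schmid and Yang~\cite{SY}. All these proofs start from an exact formula. That the maximal current phase is universal was predicted by Krug~\cite{K}, see also~\cite{KM,HKPS} for the amplitudes, and the laws in~\cite{BLD} are conjectured to be the stationary states of the whole Kardar--Parisi--Zhang class on an interval. To our knowledge, these laws have not been obtained for any exclusion process with longer jumps.
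\medskip

On the whole line, different kernels have been compared by means of Dirichlet forms. The starting point is that the difference of two generators with equal drift splits into local measure preserving pieces, see Varadhan~\cite{V}. In this way Sethuraman~\cite{Set} and Quastel and Valk\'o~\cite{QV} compare resolvents up to constant factors. Closest to our work is the paper of Quastel and Sarkar~\cite{QS}, who approach the KPZ fixed point by comparing transition probabilities with those of the TASEP on $\Z$, for initial laws near equilibrium. We borrow the splitting and the resulting error formula, but none of these results, which do not concern reservoirs or the stationary states they create.
\medskip

In this paper we show that the error is small for a different reason, namely that it has a sign. After enough local stirring has been added, any of our processes preserves the order of height functions. The modified process then lies between the TASEP and a nearest neighbour process with large symmetric part. These two have matrix product states with the same asymptotics, which forces the error to vanish. As the semigroup is a bounded analytic function of the stirring rate, the conclusion persists when the stirring is switched off. Matrix products thus enter as test functions for a model they do not solve.
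\medskip

The paper is organised as follows. Section~2 defines the model and states the results. Section~3 collects what we need from the matrix product ansatz. The comparison is carried out in Section~4 and the analytic continuation in Section~5. Section~6 completes the proofs near the triple point. Section~7 treats the maximal current phase and ends with some comments.

\section{The open exclusion process}

\subsection{Background}

Let $p\colon\Z\setminus\{0\}\to[0,\infty)$ vanish outside $[-r,r]$, and assume that its support generates the group $\Z$. We assume that the drift is positive and fix the unit of time by
\[\sum_k k\,p(k)=1.\]
Given $a,b\in(0,1)$ and $N$ large, extend $\eta\in\{0,1\}^N$ by $\eta_x=a$ for $x\le0$ and $\eta_x=b$ for $x>N$. The generator is
\begin{equation}\label{gen}
L=\sum_{x,y}p(y-x)\TT_{xy},\qquad
\TT_{xy}F(\eta)=\eta_x(1-\eta_y)\big(F(\eta^{xy})-F(\eta)\big).
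\end{equation}
The sum is over pairs with at least one site in $\{1,\dots,N\}$, and $\eta^{xy}$ is obtained by emptying $x$ and filling $y$, reservoir sites being left unchanged. As the empty configuration can be reached from any other, there is a unique stationary measure $\mu$. We write $J$ for its current. The TASEP is the case $p(1)=1$, $p(k)=0$ otherwise. Its generator, stationary measure and current are denoted $L_0$, $\mu_0$ and $J_0$.
\medskip

The \emph{height function} is defined on the bonds $z\in\{0,\dots,N\}$, where bond $z$ joins the sites $z$ and $z+1$. It takes values in
\[\HH=\{h\colon h(0)\in\Z,\ h(x)-h(x-1)=\tfrac12-\eta_x\text{ for some }\eta\in\{0,1\}^N\}.\]
The height $h(z)$ goes up by one when a particle crosses $z$ to the right, and down by one when a particle crosses it to the left. We regard all generators as acting on $\HH$, and write $P_t=e^{tL}$ and $P^0_t=e^{tL_0}$. The fluctuation fields are, for $x\in[0,1]$ and with linear interpolation,
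\[X_N(x)=\frac1{\sqrt N}\sum_{k\le xN}(2\eta_k-1),\qquad
\bar h_t(x)=\frac{h_{tN^{3/2}}(xN)-\frac14tN^{3/2}}{\sqrt N}.\]
The \emph{critical window} is the scaling
\begin{equation}\label{window}
a=\tfrac12+\tfrac u{\sqrt N},\qquad b=\tfrac12-\tfrac v{\sqrt N},\qquad u,v\in\R\text{ fixed}.
\end{equation}

The product measure $\nu_\rho$ with density $\rho$ is stationary if $a=b=\rho$, and the basic coupling preserves the sitewise order of configurations if the reservoir densities are ordered in the same way~\cite{L}. Hence, in the window, $\mu$ lies between two product measures with densities $\frac12+O(N^{-1/2})$. So does the law at any time of a process started from such a product measure. For all these laws, with $\osc h=\max h-\min h$,
\begin{equation}\label{sandwich}
X_N\text{ is tight in }C[0,1],\qquad\text{and}\qquad\E(\osc h)^2=O(N).
\end{equation}

Put $\theta_a=\log\frac a{1-a}$, $\theta_b=\log\frac b{1-b}$ and $\lambda=\theta_a-\theta_b$. The matrix product for the TASEP can be summed in the following form.

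\begin{teo}\cite{BZ}\label{twoline}
With $\Sigma_k=\sum_{i\le k}(\eta_i-\xi_i)$, the probability $\mu_0(\eta)$ is proportional to
\[\sum_{\xi\in\{0,1\}^N}\exp\Big(\lambda\min_{0\le k\le N}\Sigma_k+\theta_b\Sigma_N\Big).\]
\end{teo}

By Donsker's theorem it follows that, under $\mu_0$ and in the window, $X_N$ converges in law to $X^{u,v}=B+Y$. Here $B$ is a Brownian motion with variance $\frac12$, and $Y$ is independent of $B$ and has the law of $B$ reweighted by
\[\exp\big(4(u+v)\min Y-4vY(1)\big).\]
For $u+v>0$ this weight is a multiple of $\int_0^\infty e^{-4un-4v(n+Y(1))}\one\{n+\min Y>0\}\,dn$. Thus $Y$ is, up to a shift, a mixture of Brownian bridges conditioned to be positive, whose endpoints tend to zero as $u=v\to\infty$. In this limit $X^{u,u}$ therefore converges to
\[X^\infty=B+\tfrac1{\sqrt2}\,\mathbf e,\]
where $\mathbf e$ is an independent standard Brownian excursion. This is the law found in~\cite{DEL}.

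\subsection{Main results}

Our first result says that the kernel is invisible in the limit.

\begin{teo}\label{static}
Let $p$ be any kernel as above, and let $a,b$ be given by~\eqref{window}. Then, under the stationary measure $\mu$, the process $X_N$ converges in law in $C[0,1]$ to $X^{u,v}$.
\end{teo}

No parameter has to be adjusted. The range and the variance of the kernel affect neither the normalisation nor the boundary parameters. The same holds for the dynamics.

\begin{teo}\label{dynamic}
Let $p$ be any kernel as above, and assume~\eqref{window} with $u+v\ne0$. Start the process and the TASEP from $\nu_\rho$ with $\rho=\frac12+\frac w{\sqrt N}$, $w\in\R$, and $h_0(0)=0$. Then, for all $(t_i,x_i)\in[0,\infty)\times[0,1]$, the vector $(\bar h_{t_i}(x_i))_{i\le k}$ is tight, and for every bounded Lipschitz function $\phi$,
\[\E\,\phi\big((\bar h_{t_i}(x_i))_{i\le k}\big)-\E^{\rm TASEP}\phi\big((\bar h_{t_i}(x_i))_{i\le k}\big)\longrightarrow0.\]
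\end{teo}

For reservoir densities that do not depend on $N$ we need a further assumption. We call $p$ \emph{monotone} if $p(1)\ge p(2)\ge\cdots$ and $p(-1)\ge p(-2)\ge\cdots$.

\begin{teo}\label{maxcurrent}
Let $p$ be monotone and fix $0<b<\frac12<a<1$.
\begin{enumerate}
\item[(a)] The stationary current satisfies
\[J=\frac14+\frac3{8N}+o\Big(\frac1N\Big).\]
\item[(b)] For every $\delta\in(0,\frac12)$, under $\mu$, the process $X_N-X_N(\delta)$ converges in law in $C[\delta,1-\delta]$ to $X^\infty-X^\infty(\delta)$.
\end{enumerate}
\end{teo}

Part~(a) is a finite size correction of the universal type predicted in~\cite{KM}. In part~(b), the square root behaviour of the excursion at its endpoints is the integrated form of Krug's law, by which the density approaches $\frac12$ like the inverse square root of the distance to the boundary. Theorem~\ref{maxcurrent} for kernels that are not monotone, and the case $\delta=0$ of part~(b), are not covered by our proofs.

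\section{Matrix product ansatz}

Throughout, $c$ and $C$ are positive constants that do not depend on $N$. In Sections~3 and~4 they are uniform for $a,b$ in compact subsets of $(0,1)$.

\subsection{A reference measure}

Let $m$ be the infinite measure on $\HH$ with
\[m(h)\propto\exp\big(\theta_ah(0)-\theta_bh(N)\big),\qquad m\{h(0)=0\}=N^{-1/2}.\]
Note that $m(h+1)=e^\lambda m(h)$. Scalar products, norms and adjoints refer to $\ell^2(m)$. Put $\Lambda=b-a$. In the window we have
\begin{equation}\label{Lambda}
\lambda\sqrt N\to4(u+v),\qquad\Lambda+\lambda/4=O(N^{-3/2}).
\end{equation}

For $0\le i\le N$ let $W_i$ be the set of bonds within distance $r$ of $i$. The \emph{$i$-class} of $h$ is the finite set of height functions that agree with $h$ outside $W_i$. We write $\omega_iF(h)$ for the difference between the largest and the smallest value of $F$ on this class. If $h$ can be raised by one at $z$, the result is denoted $h^z$, and $(h,h^z)$ is called an \emph{edge}. Finally, put
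\[S_z=\TT_{z,z+1}+\TT_{z+1,z},\qquad S=\sum_{z=0}^NS_z.\]

\begin{lem}\label{reference}
\begin{enumerate}
\item[(a)] Each $S_z$ is self-adjoint, and $L^*=\hat L+\Lambda$, where $\hat L$ is the generator with kernel $p(-\,\cdot)$ and the same reservoirs.
\item[(b)] We have $L-L_0=\sum_iM_i$, where $M_i$ has bounded entries, acts within $i$-classes, and satisfies $M_i1=M_i^*1=0$.
\item[(c)] If the process starts from $\nu_a$, then $\E\,e^{-\lambda(h_t(N)-h_0(N))}=e^{\Lambda t}$.
\end{enumerate}
\end{lem}

\begin{proof}
The jumps $x\to y$ and $y\to x$, taken with rates $\eta_x(1-\eta_y)$ and $\eta_y(1-\eta_x)$, are in detailed balance with respect to $m$, also if one of the sites belongs to a reservoir. Hence
\[\TT_{xy}^*=\TT_{yx}+\eta_y-\eta_x.\]
Consider the operators
\[p(y-x)\Big(\TT_{xy}-\operatorname{sgn}(y-x)\sum_z\TT_{z,z+1}\Big),\]
where $z$ runs over the bonds in $\{0,\dots,N\}$ between $x$ and $y$. Their adjoints annihilate constants, by telescoping. Their sum is $L-L_0$, because the drift is one. Assigning each pair $(x,y)$ to one of the bonds $i$ it crosses gives~(b). As $L_0^*1=b-a$, we also get~(a). For~(c), sum the identity $mP_t=e^{\Lambda t}m$ over all height functions with a given value at $N$. On this set $m$ is proportional to $\nu_a$, and the dynamics commutes with shifts of the height.
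\end{proof}

Part~(c) is an instance of the Gallavotti--Cohen symmetry~\cite{LS}. If $M$ is an operator with the properties of $M_i$, we may subtract constants from both $f$ and $G$ to see that, on every $i$-class $\mathcal C$,
\begin{equation}\label{sector}
\Big|\sum_{\mathcal C}m\,f\,MG\Big|\le C\sum_{\mathcal C}m\,\omega_if\,\omega_iG.
\end{equation}

\subsection{The comparison states}

For $0\le q<1$ let
\[L_q=L_0+\frac q{1-q}\,S.\]
This is the nearest neighbour process with drift one and ratio $q$ between left and right jump rates. Let $\mu_q$ and $J_q$ be its stationary measure and current. In this subsection $a>b$.

We use the representation of Enaud and Derrida~\cite{ED}, written with two lines as in~\cite{BLD2,HY}. Put $[n]=1-q^n$ for $n\ge1$ and $[n]=0$ otherwise. Define matrices and vectors indexed by $n\ge1$ through
\[D_{n,n}=D_{n,n+1}=E_{n,n}=E_{n,n-1}=[n],\qquad
\mathsf w_n=e^{-\theta_an},\qquad\mathsf v_n=e^{\theta_bn}[n],\]
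all other entries being zero. From $[n+1]-q[n]=1-q$ one checks that
\begin{gather*}
DE-qED=(1-q)(D+E),\\
\mathsf w^{\sf T}\big(aE-q(1-a)D\big)=(1-q)\mathsf w^{\sf T},\qquad
\big((1-b)D-qbE\big)\mathsf v=(1-q)\mathsf v.
\end{gather*}
All products converge, since $\lambda>0$. By~\cite{DEHP}, $\mu_q(\eta)$ is proportional to $\mathsf w^{\sf T}\prod_x(\eta_xD+(1-\eta_x)E)\,\mathsf v$, and
\[J_q=Z_{N-1}/Z_N,\qquad Z_k=\mathsf w^{\sf T}(D+E)^k\mathsf v.\]
Writing the summation indices as $n_z=\ell(z)-h(z)$ with $\ell\in\HH$, we obtain
\begin{equation}\label{gq}
\mu_q(\eta)=m(h)g_q(h),\qquad
g_q(h)\propto\sum_{\ell\in\HH}\frac1{m(\ell)}\prod_{z=0}^N[\ell(z)-h(z)],
\end{equation}
for any height function $h$ belonging to $\eta$. In particular $g_q$ is \emph{decreasing} for the pointwise order on $\HH$.

\begin{lem}\label{harnack}
If $q\ge\frac12$, then for every edge $(h,h^z)$ with $z\in W_i$,
\[g_q(h)-g_q(h^z)\ge c\,\omega_ig_q(h),\]
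where $c$ does not depend on $q$.
\end{lem}

\begin{proof}
Up to a common factor, the left hand side equals
\[\sum_\ell m(\ell)^{-1}\,\one\{n_z\ge1\}\,q^{n_z}\prod_{y\ne z}[n_y].\]
Take another edge $(h',h'^{z'})$ of the same class and put $R=2r+1$. We compare the term $\ell$ for the first edge with the term $\ell+2R$ for the second. The new gaps satisfy $n_y+R\le n'_y\le n_y+3R$, and $|n_z-n_{z'}|\le R$. Hence $[n'_y]\ge[n_y]$ for all $y$, $[n'_z]\ge[n_{z'}]$, and $n_z\le n'_{z'}\le n_z+4R$. The second term is thus at least $e^{-2R\lambda}q^{4R}$ times the first. So the increments of $g_q$ along all edges of a class are comparable, and their sum bounds $\omega_ig_q$.
\end{proof}

\begin{lem}\label{convex}
The sequence $\log Z_k$ is convex.
\end{lem}

\begin{proof}
All $2\times2$ minors of $D+E$ are nonnegative. The ratios
\begin{align*}
(\mathsf w^{\sf T}(D+E))_n/\mathsf w_n&=2[n]+e^{-\theta_a}[n+1]+e^{\theta_a}[n-1],\\
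((D+E)\mathsf v)_n/\mathsf v_n&=2[n]+e^{\theta_b}[n+1]+e^{-\theta_b}[n-1]
\end{align*}
are nondecreasing in $n$. The Cauchy--Binet formula gives $Z_{k-1}Z_{k+1}-Z_k^2\ge0$.
\end{proof}

\subsection{The current}

For the TASEP, and all $a,b$, it is shown in~\cite{DEHP} that $J_0=Z_{N-1}/Z_N$ where, up to a factor independent of $k$,
\[Z_k=\sum_{n=1}^k\frac{n\,(2k-1-n)!}{k!\,(k-n)!}\sum_{i=0}^na^{-i}(1-b)^{i-n}.\]
Passing from $k=N$ to $k=N-1$ multiplies the term $n=y\sqrt N$ by
\[\frac{N(N-n)}{(2N-1-n)(2N-2-n)}=\frac14+\frac1N\Big(\frac38-\frac{y^2}{16}\Big)+o\Big(\frac1N\Big).\]
By Stirling's formula the terms have Gaussian decay in $y$. In the window we get, locally uniformly in $u$ and $v$,
\begin{equation}\label{j}
N\big(J_0-\tfrac14\big)\longrightarrow j(u,v):=\tfrac38-\tfrac1{16}\langle y^2\rangle,
\end{equation}
where the average is taken under the density on $y>0$ proportional to
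\[y\,e^{-y^2/4}\int_0^ye^{-2us-2v(y-s)}\,ds.\]
If $a=1$ the same holds with the integral replaced by $e^{-2vy}$. Increasing $u$ or $v$ multiplies the density by a strictly decreasing function of $y$, so $j$ is strictly increasing in each variable. Moreover $j(u,u)\to\frac38$ as $u\to\infty$.

\begin{prop}\label{same}
Fix $q<1$ and assume~\eqref{window} with $u+v>0$. Then $\mu_q/\mu_0\to1$ uniformly, and $J_q\le J_0+o(1/N)$.
\end{prop}

\begin{proof}
The sum in~\eqref{gq} is at most its value for $q=0$. Shifting $\ell$ upwards by $n=\lceil\log^2N\rceil$ shows that it is at least $e^{-\lambda n}(1-q^n)^{N+1}=1-o(1)$ times this value. This proves the first claim. It also shows that $Z^q_k/Z^0_k\to1$ uniformly in $k\le N$, where the superscript indicates the value of $q$. With $k=\lfloor\varepsilon N\rfloor$, Lemma~\ref{convex} gives
\[\log J_q\le\frac1k\log\frac{Z^q_{N-k}}{Z^q_N}=\frac1k\log\frac{Z^0_{N-k}}{Z^0_N}+o\Big(\frac1N\Big).\]
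Apply~\eqref{j} to the system sizes between $N-k$ and $N$, and let $\varepsilon\downarrow0$.
\end{proof}

We can now explain our approach. By~\eqref{sector}, the difference between two dynamics is controlled by a product of two gradients, that of a density and that of an observable. If both functions are monotone, this product can also be bounded from \emph{below} by the effect of a symmetric perturbation. Adding a symmetric part therefore changes expectations in a definite direction, and by Proposition~\ref{same} the total change is negligible. The densities $g_q$ are monotone by~\eqref{gq}. Our first task is to make the observables monotone.

\section{Monotone dynamics: A comparison with two matrix products}

Define the local stirring operators and the modified generators
\[\Pi_i^t=\exp\Big(t\sum_{z\in W_i}S_z\Big),\qquad
U=\sum_{i=0}^N(\Pi_i^1-1),\qquad L^K=L+KU,\qquad P^K_t=e^{tL^K}.\]
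For $K\ge0$ this is a Markov generator. The operator $\Pi_i^1-1$ is self-adjoint and has the properties of $M_i$ in Lemma~\ref{reference}(b).

\begin{lem}\label{strict}
If $F$ is increasing, then so is $\Pi^t_iF$. Moreover, for $t\in[\frac14,1]$ and every edge with $z\in W_i$,
\[\Pi_i^tF(h^z)-\Pi_i^tF(h)\ge c\,\omega_iF(h).\]
\end{lem}

\begin{proof}
Run two ordered copies of the dynamics. Use common clocks at the bonds where their heights agree, and independent clocks elsewhere. This preserves the order, which gives the first claim. For the second it suffices to show that the pair, started from an edge, can reach every edge of the same class. Indeed, there are finitely many types of classes, and $\omega_iF$ is at most the sum of the increments of $F$ along the edges.

Write an edge as a word in which one factor, equal to $10$ in the lower and $01$ in the upper configuration, is replaced by $\star$. A single move exchanges two neighbouring ordinary letters. The factor $\star0$ becomes $0\star$ if the upper copy is raised at its second bond and then the lower copy at its first bond. The factor $\star1$ becomes $1\star$ if the lower copy is lowered at its second bond and then the upper copy at its first bond. The reverse moves are analogous. If $W_i$ contains a boundary bond, the reservoir acts as an additional site whose letter can be chosen freely. These moves connect all edges of a class.
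\end{proof}

\begin{lem}\label{monotone}
If $K$ is sufficiently large, independently of $N$, then $P^K_t$ preserves increasing functions.
\end{lem}

\begin{proof}
Write $L=\sum_iL_i$, where $L_i$ consists of the jumps assigned to $i$ in the proof of Lemma~\ref{reference}. These jumps and their rates involve only heights in $W_i$. Let $F$ be increasing, fix an edge $(h,h^z)$, and write $\nabla$ for the increment along it.

If $z\notin W_i$, then $L_i$ makes the same moves from $h$ and from $h^z$, so $\nabla L_iF\ge-C\nabla F$. Also $\nabla\Pi^1_iF\ge0$. If $z\in W_i$, then $|\nabla L_iF|\le C\omega_iF$, while $K\nabla\Pi_i^1F\ge Kc\,\omega_iF$ by Lemma~\ref{strict}. For $K\ge C/c$ it follows that $L^K+C_{N,K}$ preserves increasing functions, for a suitable constant $C_{N,K}$. Hence so does its exponential.
\end{proof}

Let $\GG$ be the set of increasing functions $G$ on $\HH$ with $G(h+1)=G(h)+1$. An example is $G(h)=h(z)$. Every $G\in\GG$ is $1$-Lipschitz for the supremum norm. As $G(h)-h(0)$ depends only on $\eta$, we have $\mu_q(L_qG)=J_q$. For $a>b$ put
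\[\BB_q(G)=\sum_{h\colon h(0)=0}m(h)\sum_{i=0}^N\omega_ig_q(h)\,\omega_iG(h).\]

\begin{prop}\label{comparison}
Let $a>b$ and $G\in\GG$.
\begin{enumerate}
\item[(a)] If $K$ is sufficiently large, then $\mu_0(L^KG)\ge J_0+\BB_0(G)$.
\item[(b)] For every $K\ge0$ there is $q<1$ such that $\mu_q(L^KG)\le J_q$.
\end{enumerate}
The thresholds for $K$ and $q$ depend neither on $N$ nor on $G$.
\end{prop}

\begin{proof}
All the summands below are invariant under shifts of the height. In the terms with index $i$ we may therefore fix the height at a bond outside $W_i$ instead of at $0$, and sum class by class.

If $f$ and $G$ are increasing, then on each class
\[-\sum m\,f\,S_zG=\sum_{\text{edges at }z}m(h)\,\kappa_z\,\big(f(h^z)-f(h)\big)\big(G(h^z)-G(h)\big),\]
where $\kappa_z\in\{1,a,1-b\}$ is the rate of raising $z$. All terms are nonnegative. We use this together with
\[1-\Pi^1_i=-\int_0^1\Pi_i^{t/2}\sum_{z\in W_i}S_z\,\Pi_i^{t/2}\,dt,\]
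and apply Lemma~\ref{strict} to both $f=-g_0$ and $G$ for $t\ge\frac12$. The result is $\mu_0(UG)\ge c\,\BB_0(G)$. By~\eqref{sector},
\[\mu_0\big((L^K-L_0)G\big)\ge(cK-C)\,\BB_0(G),\]
which proves~(a).

The same identity with $f=-g_q$, and Lemma~\ref{harnack}, give $\mu_q(SG)\ge c\,\BB_q(G)$ for $q\ge\frac12$. Hence, by~\eqref{sector},
\[\mu_q\big((L^K-L_q)G\big)\le\Big(C(1+K)-\frac{c\,q}{1-q}\Big)\BB_q(G).\]
This is nonpositive for $q$ close to one.
\end{proof}

Fix $K_0$ such that Lemma~\ref{monotone} and Proposition~\ref{comparison}(a) apply for $K\ge K_0$. The following estimate is the core of the paper.

\begin{prop}\label{small}
Assume~\eqref{window} with $u+v>0$. Let $K\ge K_0$ and $T=\tau N^{3/2}$ with $\tau$ fixed. Then, uniformly in $G\in\GG$,
\[\int_0^T\BB_0(P^K_tG)\,dt=o(\sqrt N).\]
\end{prop}

\begin{proof}
By Lemma~\ref{monotone}, $P^K_tG\in\GG$. Put
\[H=P^K_TG-G=\int_0^TL^KP^K_tG\,dt.\]
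With $q$ chosen as in Proposition~\ref{comparison}, we get
\[\int_0^T\BB_0(P_t^KG)\,dt\le T(J_q-J_0)+\mu_0(H)-\mu_q(H).\]
The first term is at most $o(\sqrt N)$ by Proposition~\ref{same}. The function $H$ is shift invariant and $2$-Lipschitz, so it differs from a constant by at most $2\osc h+2$. By Proposition~\ref{same} and~\eqref{sandwich}, $\mu_0(H)-\mu_q(H)=o(\sqrt N)$.
\end{proof}

\section{General dynamics: Analytic continuation}

We work in the window. A \emph{slab at time $t$} is a set $\{|h(0)-t/4|\le C\sqrt N\}$. We call a sequence of functions $\Phi$ on $\HH$ \emph{admissible} if it is bounded and there are $C$ and $G\in\GG$, where $G$ may depend on $N$, such that both functions $CN^{-1/2}G\pm\Phi$ are increasing. Smooth compactly supported functions of finitely many rescaled heights are admissible, with $G$ the average of these heights. Admissibility is preserved under products, under $P^0_t$, and under $P^K_t$ for $K\ge K_0$. Admissible functions are uniformly Lipschitz in $h/\sqrt N$.

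\begin{prop}\label{operator}
Let $u+v>0$ and $T=\tau N^{3/2}$. If $\Phi$ is admissible and supported in a slab at time $T$, then for every slab $A$ at time zero,
\[\big\|\one_A(P_T\Phi-P_T^0\Phi)\big\|\longrightarrow0.\]
\end{prop}

\begin{proof}
Put $\Delta^K=P^K_T\Phi-P^0_T\Phi$. We first show that $\|\one_A\Delta^K\|\to0$ for $K\ge K_0$, and then pass to $K=0$.
\smallskip

\emph{Step 1: Test functions.} Let $m^-$ be the multiple of $1/m$ with $m^-\{h(0)=0\}=N^{-1/2}$. By~\eqref{gq},
\[g_0(h)=c_N\sum_\ell m^-(\ell)\one\{h<\ell\}.\]
The normalisation of $\mu_0$ gives $1\le c_NN^{-1/2}m^-\{\ell(0)>0\}$, so that $c_N\ge c\sqrt N$ by~\eqref{Lambda}. Let $\psi\ge0$ be a bounded continuous function on $C[0,1]$ which vanishes when the value at $0$ lies outside a bounded interval. Put
\[f(h)=\sum_\ell\psi(\bar\ell)\,m^-(\ell)\one\{h<\ell\},\qquad
\tilde f(h)=\sum_{k\in\Z}e^{\lambda k}f(h+k),\]
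where $\bar\ell(x)=\ell(xN)/\sqrt N$. The function $\tilde f$ has the same form as $f$, with $\psi(\bar\ell)$ replaced by $\sum_k\psi(\overline{\ell+k})\le C\sqrt N$. Hence $Cg_0-\tilde f$ is nonnegative and decreasing.

Let $f_t=(P^0_t)^*f$ and $\tilde f_t=(P^0_t)^*\tilde f$. By Lemma~\ref{reference}(a), $(P_t^0)^*$ is a positive multiple of the semigroup of a TASEP moving to the left. It preserves decreasing functions, commutes with shifts and fixes $g_0$. Therefore $f_t$ and $Cg_0-\tilde f_t$ are decreasing. On decreasing functions $\omega_i$ is additive, since each class has a least and a greatest element. We conclude that
\begin{equation}\label{domination}
\sum_ke^{\lambda k}\omega_if_t(h+k)=\omega_i\tilde f_t(h)\le C\,\omega_ig_0(h).
\end{equation}

\emph{Step 2: Large $K$.} For $K\ge K_0$, Lemma~\ref{monotone} gives $\omega_iP_t^K\Phi\le CN^{-1/2}\omega_iP^K_tG$. By Duhamel's formula, \eqref{sector}, \eqref{domination} and Proposition~\ref{small},
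\[|\langle f,\Delta^K\rangle|
=\Big|\int_0^T\big\langle f_t,(L^K-L_0)P^K_{T-t}\Phi\big\rangle\,dt\Big|
\le\frac C{\sqrt N}\int_0^T\BB_0(P^K_{T-t}G)\,dt\longrightarrow0.\]

The functions $\Delta^K$ are bounded and uniformly Lipschitz in the rescaled profile. Extend them to $C[0,1]$, keeping these bounds, and let $\Delta$ be a subsequential limit, uniform on compact sets. By Donsker's theorem the rescaled measures $m$ and $m^-$ converge, on slabs, to measures $m_\infty$ and $m^-_\infty$. Under these, the value at $0$ has density $e^{\pm4(u+v)y}$ and the increments form an independent Brownian motion with drift. As $m$ has exponentially small mass below a slab, we obtain
\[\int\psi(\ell)\int_{\{h<\ell\}}\Delta(h)\,m_\infty(dh)\,m^-_\infty(d\ell)=0\]
for all $\psi$. The inner integral is continuous in $\ell$ and $m_\infty^-$ has full support, so the inner integral vanishes for every $\ell\in C[0,1]$. The sets $\{h<\ell\}$ have finite $m_\infty$-measure, are closed under intersection, exhaust the space and generate its Borel $\sigma$-field. Hence $\Delta=0$, and $\|\one_A\Delta^K\|\to0$ by bounded convergence.
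\smallskip

\emph{Step 3: Complex $K$.} For fixed $N$ the operators $L$ and $U$ are bounded on $\ell^2(m)$, so $\Delta^K$ is an entire function of $K$. Since $L^*1=\Lambda$, every complex $\varphi\in\ell^2(m)$ satisfies
\[\operatorname{Re}\langle\varphi,L\varphi\rangle=\tfrac\Lambda2\|\varphi\|^2-\mathcal D(\varphi),\qquad
\mathcal D(\varphi)=\tfrac12\sum_{h\ne h'}m(h)L(h,h')|\varphi(h')-\varphi(h)|^2.\]
Moreover,
\[0\le-\langle\varphi,U\varphi\rangle\le-C\langle\varphi,S\varphi\rangle\le C\,\mathcal D(\varphi).\]
The middle inequality follows from $1-e^{-x}\le x$. The last one is the usual path argument. As the support of $p$ generates $\Z$, an exchange of two neighbouring sites is a product of boundedly many exchanges inside the interval, at distances $k$ with $p(k)+p(-k)>0$. A flip at a boundary bond is itself a jump of $L$ or the reverse of one.

It follows that there is $c>0$ such that
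\begin{equation}\label{contraction}
\|P^K_t\|\le e^{\Lambda t/2}\qquad\text{whenever }\operatorname{Re}K>-c.
\end{equation}
The same bound holds for $P^0_t$. As $\|\Phi\|^2\le Ce^{\lambda T/4}$, we see from~\eqref{Lambda} that $\|\Delta^K\|\le C$ on this half-plane, uniformly in $N$.

Choose unit vectors $\varphi_N$ with $\langle\varphi_N,\one_A\Delta^0\rangle=\|\one_A\Delta^0\|$. The functions $K\mapsto\langle\varphi_N,\one_A\Delta^K\rangle$ are holomorphic and uniformly bounded on the half-plane. By Step~2 they tend to zero on $[K_0,\infty)$. By Vitali's theorem they tend to zero at $K=0$.
\end{proof}

\begin{cor}\label{multitime}
Let $u+v\ne0$ and $0=t_0<t_1<\dots<t_k$. Let each $\phi_i$ be a smooth compactly supported function of finitely many values of a profile, among them the value at $0$. Then
\[\sum_{h\in\HH}m(h)\big(\E_h-\E_h^{\rm TASEP}\big)\prod_{i=0}^k\phi_i(\bar h_{t_i})\longrightarrow0.\]
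\end{cor}

\begin{proof}
Suppose first that $u+v>0$, and replace the semigroup by that of the TASEP one time interval after another, beginning with the last. At each step the function on which the semigroups act is admissible and supported in a slab. Measure the error at time $t_iN^{3/2}$ in the $\ell^2$ norm of $e^{\Lambda t_iN^{3/2}}m$. By~\eqref{Lambda} this measure gives bounded mass to the slabs at that time. Hence the error tends to zero by Proposition~\ref{operator} and a shift of the height. By~\eqref{contraction} it is not increased by the remaining semigroups.

If $u+v<0$, put $T=t_kN^{3/2}$ and reverse time by Lemma~\ref{reference}(a). Then apply the map $h\mapsto\lfloor T/4\rfloor-h$, which exchanges particles and holes. It turns $\hat L$ into the generator with kernel $p$ and reservoirs $1-a$, $1-b$. By~\eqref{Lambda} it turns $e^{\Lambda T}m$ into a bounded multiple of the reference measure for these reservoirs. The same applies to the TASEP. This reduces the claim to the parameters $(-u,-v)$.
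\end{proof}

\section{The stationary measure}

To pass from finite times to stationarity we need to know that the TASEP forgets its initial state in a time of order $N^{3/2}$. For fixed boundary rates, see Schmid and Sly~\cite{SS}. We give a short proof of the statement we need. Besides the window with $u+v\ne0$, we allow the \emph{one-sided case} $a=1$, $b=\frac12-\frac v{\sqrt N}$ with $v\ge0$.

In the one-sided case Theorem~\ref{twoline} holds by continuity, with $\Sigma$ restricted to be nonnegative. So $\Sigma$ is a discrete meander reweighted by $e^{\theta_b\Sigma_N}\le1$. Given $\Sigma$, the difference $\sqrt NX_N-\Sigma$ is a sum of independent signs, one for each flat step of $\Sigma$. Thus $\mu_0$ again satisfies $\E(\osc h)^2=O(N)$, and $X_N$ converges to the sum of $B$ and an independent continuous process.

\begin{lem}\label{mixing}
Consider the TASEP and let $T=\tau N^{3/2}$.
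\begin{enumerate}
\item[(a)] In the window, and for the initial laws of Theorem~\ref{dynamic}, $\bar h_\tau(x)$ is bounded in $L^2$ as $N\to\infty$.
\item[(b)] Couple a stationary copy with a copy started from a sitewise larger configuration. The probability that their configurations differ at time $T$ tends to zero as $N\to\infty$ and then $\tau\to\infty$. In the window the same holds for a sitewise smaller configuration.
\end{enumerate}
\end{lem}

\begin{proof}
We use the variational coupling of Sepp\"al\"ainen~\cite{Sep}. Put Poisson marks on each bond, at rate $a$ on bond $0$, rate $1-b$ on bond $N$ and rate one elsewhere. A mark at $z$ replaces $h(z)$ by $\frac12$ plus the smallest neighbouring height. Induction over the marks gives
\begin{equation}\label{paths}
h_t(x)=\min_y\{h_0(y)+d_t(y,x)\},
\end{equation}
where $2d_t(y,x)$ is the least number of steps of a nearest neighbour path from $(y,0)$ to $(x,t)$ that avoids the marks. Minimising paths are called geodesics. By time reversal, $d_t$ has the same law as its transpose.

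Let $h^*$ be stationary with $h_0^*(0)=0$. By~\eqref{paths}, changing the initial profile changes the solution by at most the same amount in the supremum norm. Lemma~\ref{reference}(c), \eqref{Lambda} and~\eqref{j} therefore show that either the positive or the negative part of $h^*_t(0)-J_0t$ has mean at most $C_\tau\sqrt N$ for $t\le T$. In the one-sided case we use here that the height is at least that for $a=\frac12+N^{-1/2}$. As the variable is centred,
\[\E|h^*_t(0)-J_0t|\le C_\tau\sqrt N\qquad\text{for }t\le T.\]

For an arbitrary initial profile put $V_t=\min h_t-\min h_0-J_0t$. By~\eqref{paths}, $V_t+J_0t$ lies between the minimum and the maximum of the function $y\mapsto\min_xd_t(y,x)$. By transposition this function has the law of the solution with zero initial data, which differs from $h_t^*$ by at most $\osc h^*_0$. Hence, uniformly in the initial profile,
\[|\E V_t|\le C\sqrt N\quad\text{for all }t,\qquad\E|V_t|\le C_\tau\sqrt N\quad\text{for }t\le T.\]
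The jumps of $V$ are at most one. By the second bound and Ottaviani's inequality, $\sup_{t\le T}|V_t|$ exceeds a suitable multiple of $\sqrt N$ with probability at most $\frac13$, for every initial profile. The strong Markov property then gives exponential tails on the scale $\sqrt N$. In particular $\E V_T^2\le C_\tau N$, and~(a) follows from~\eqref{sandwich} and~\eqref{j}.

Splitting a long time into $k$ intervals of length $T$, and centring each increment of $V$ given the past, we get $\E|V_{kT}|\le(Ck+C_\tau\sqrt k)\sqrt N$. Since $C$ does not depend on $\tau$, this implies
\begin{equation}\label{lln}
\lim_{\tau\to\infty}\limsup_{N\to\infty}\frac{\E|V_T|}{\tau\sqrt N}=0.
\end{equation}

Now add marks on bond $N$ so as to increase $v$ by a fixed amount, avoiding $u+v=0$. Let $h'$ be the resulting process started from $h_0^*$. Apply~\eqref{lln} to both systems. As $j$ is strictly increasing, we have $h'_T(0)>h^*_T(0)$ with probability tending to one. In this event a geodesic of $h^*$ ending at $(0,T)$ visits bond $N$, for otherwise it would avoid the new marks.

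This geodesic then meets a geodesic ending at $(N,T)$ of any other solution $h$. Exchanging their final portions gives
\[h_T(0)+h^*_T(N)\le h_T(N)+h^*_T(0).\]
So $h_T$ has no more particles than $h^*_T$. If it is sitewise larger, the configurations agree. The last claim follows by reflecting the interval and exchanging particles and holes.
\end{proof}

We can now prove the results on the critical window.

\begin{proof}[Proof of Theorem~\ref{dynamic}]
Shift the initial profile by an independent integer whose rescaled law approximates a smooth density on $[-\varepsilon,\varepsilon]$. This changes both expectations by $O(\varepsilon)$. The new initial law has a density with respect to $m$ which depends only on $\bar h_0(0)$ and $\bar h_0(1)$. It can be approximated in $\ell^1(m)$, uniformly for large $N$, by a function $\phi_0$ as in Corollary~\ref{multitime}.

The corollary therefore shows that the two finite dimensional distributions have the same vague limit along any subsequence on which one of them converges. For the TASEP they are tight by Lemma~\ref{mixing}(a). Hence no mass escapes for the other process either, and the weak limits agree. Let $\varepsilon\downarrow0$.
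\end{proof}

\begin{proof}[Proof of Theorem~\ref{static}]
If $u+v=0$, then $\mu=\nu_a$ and the claim is Donsker's theorem. Otherwise couple a stationary copy $\eta$ with copies $\eta^-\le\eta\le\eta^+$ started from $\nu_{a\wedge b}$ and $\nu_{a\vee b}$. At time $\tau N^{3/2}$ the corresponding fields satisfy
\[\E\sup_x|X_N^+(x)-X_N(x)|\le\E X_N^+(1)-\E X_N^-(1).\]
By Theorem~\ref{dynamic} and~\eqref{sandwich}, the right hand side differs by $o(1)$ from the same quantity for the TASEP. By Lemma~\ref{mixing}(b) and~\eqref{sandwich}, the latter tends to zero as $N\to\infty$ and then $\tau\to\infty$.

Again by Theorem~\ref{dynamic}, $X_N^+$ has asymptotically the same finite dimensional distributions for both dynamics. Letting $\tau\to\infty$, we see that $X_N$ has the same finite dimensional limits under $\mu$ and under $\mu_0$. Tightness is~\eqref{sandwich}, and the limit under $\mu_0$ is $X^{u,v}$.
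\end{proof}

\section{The maximal current phase}

In this section $p$ is monotone, and superscripts indicate the reservoir densities. For such kernels no stirring is needed. The coupling in the next lemma is of the kind used in~\cite{FLS}.

\begin{lem}\label{ordered}
The semigroup $P_t$ preserves increasing functions. For increasing $G$, the function $P_tG$ is nondecreasing in $a$ and nonincreasing in $b$. So is the current $J$.
\end{lem}

\begin{proof}
Consider an edge $(h,h^z)$ with $0<z<N$. Jumps that involve neither $z$ nor $z+1$ are made together. A jump between $z$ and $z+1$ makes the two copies equal. For each other site $y$, match the jump from this pair of sites to $y$ in the two copies, and likewise the jump from $y$ to the pair. Matched jumps make the copies equal. By monotonicity of $p$, the rate is at least as large in the upper copy if the jump goes to the right, and in the lower copy if it goes to the left. So unmatched jumps preserve the order.

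If $z$ is a boundary bond, every jump involving the end site either makes the copies equal, raises the upper one, or lowers the lower one. In all cases $L+C_N$ preserves increasing functions for a large constant $C_N$, which gives the first claim. Increasing $a$ or decreasing $b$ increases $LG$ for increasing $G$. The remaining claims follow from Duhamel's formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{maxcurrent}]
(a) By Lemma~\ref{ordered} and Proposition~\ref{comparison}(b) with $K=0$, there is $q<1$ such that $\mu_q(P_tG-G)\le tJ_q$ for all $G\in\GG$ and all $t$. Letting $t\to\infty$ gives $J\le J_q$. For fixed $a>\frac12>b$ it is known that $Z_k$ is asymptotic to a positive multiple of $4^kk^{-3/2}$, see~\cite{USW,BW}. Using Lemma~\ref{convex} as in the proof of Proposition~\ref{same}, we obtain
\[J\le J_q\le\tfrac14+\tfrac3{8N}+o\big(\tfrac1N\big).\]

For the lower bound let $a'=\frac12+\frac u{\sqrt N}$ and $b'=\frac12-\frac u{\sqrt N}$ with $u>0$. Start the process with these reservoirs from $\nu_{a'}$, and let $T=\tau N^{3/2}$. As $P_T$ preserves $\GG$, a comparison with the stationary process gives
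\[\E h_T(N)=J^{a',b'}T+O(\sqrt N),\]
with a constant independent of $\tau$. The same holds for the TASEP. The negative part of $\bar h_\tau(1)$ is uniformly integrable by Lemma~\ref{reference}(c). For the TASEP the whole variable is, by Lemma~\ref{mixing}(a). Theorem~\ref{dynamic}, Fatou's lemma and the limit $\tau\to\infty$ therefore give
\begin{equation}\label{lower}
\liminf_{N\to\infty}N\big(J^{a',b'}-\tfrac14\big)\ge j(u,u).
\end{equation}
Since $J\ge J^{a',b'}$ for large $N$, and $j(u,u)\to\frac38$, part~(a) follows.
\medskip

(b) Couple the stationary processes with reservoirs $(a,b')$ and $(a',b')$ so that the first is sitewise larger. Let $\mathcal N$ be the number of sites to the right of $\delta N$ at which they differ. We claim that, for every $\varepsilon\in(0,1)$,
\begin{equation}\label{claim}
\lim_{u\to\infty}\limsup_{N\to\infty}\prob\{\mathcal N>\varepsilon\sqrt N\}=0.
\end{equation}
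By symmetry the analogous statement then holds for $(a',b)$ and $(a',b')$ to the left of $(1-\delta)N$. Both $\mu^{a,b}$ and $\mu^{a',b'}$ lie between $\mu^{a',b}$ and $\mu^{a,b'}$. So~(b) follows from~\eqref{claim}, Theorem~\ref{static} and the convergence of $X^{u,u}$ to $X^\infty$.

To prove~\eqref{claim} we show that many discrepancies would produce a difference of the currents. Let $h$ and $h'$ be the height functions of the two processes, with $h_0(N)=h'_0(N)$. Then $h_0\ge h_0'$, and $h_0-h_0'\ge\mathcal N$ on $[0,\delta N]$. Let $G(h)=h(N)$ and let $P'$ be the semigroup for $(a',b')$. By Lemma~\ref{ordered}, part~(a) and~\eqref{lower},
\begin{equation}\label{upper}
\E\big[P'_TG(h_0)-P_T'G(h_0')\big]\le\big(J^{a,b'}-J^{a',b'}\big)T
\le\tau\sqrt N\big(\tfrac38-j(u,u)+o(1)\big).
\end{equation}
The variable on the left is nonnegative. We bound it from below on the event
\[\Omega_M=\{\mathcal N>\varepsilon\sqrt N,\ \osc h_0'\le M\sqrt N\}.\]
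On this event choose $\tilde h\in\HH$ between $h_0'$ and $h_0$ with $\tilde h-h_0'\ge\frac\varepsilon2\sqrt N$ on $[0,\delta N/2]$, in such a way that the rescaled $\tilde h$ is tight. This is achieved by adding a fixed continuous bump of height $\varepsilon$ to the rescaled $h_0'$, approximating the result in $\HH$, and truncating at $h_0'$ and $h_0$.

Consider first the TASEP with reservoirs $(a',b')$. By~\eqref{paths}, the solutions started from $\tilde h$ and from $h_0'$ differ at $(N,T)$ by at least $\frac\varepsilon2\sqrt N$ whenever
\begin{equation}\label{steep}
d_T(y,N)\ge d_T(0,N)+(M+1)\sqrt N\qquad\text{for all }y\ge\delta N/2.
\end{equation}
By transposition, $d_T(\cdot,N)$ has the law of the height function of a TASEP started from the full configuration. The event~\eqref{steep} is decreasing in the configuration, so its probability is at least that for the reservoirs $(1,\frac12)$. Under the stationary measure for these reservoirs the probability is bounded away from zero, because of the Brownian component of the limit. By Lemma~\ref{mixing}(b) there are thus $\tau$ and $c_M>0$, \emph{independent of $u$}, such that~\eqref{steep} has probability at least $c_M$ for large $N$.

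This transfers to our process. If $\Phi$ is a bounded Lipschitz function of $\bar h_\tau(1)$, then $P_T'\Phi$ and its TASEP counterpart are uniformly Lipschitz in the rescaled initial profile. Theorem~\ref{dynamic} includes time zero, and Brownian motion has full support. So their difference tends to zero uniformly along tight initial data. Take $\Phi$ to be $\bar h_\tau(1)$ truncated at a high level. As $G-\sqrt N\Phi$ is increasing, we obtain
\[\E\big[P'_TG(h_0)-P_T'G(h_0')\big]\ge\sqrt N\big(\tfrac14c_M\varepsilon\,\prob(\Omega_M)-o(1)\big).\]
Together with~\eqref{upper}, this shows that $\prob(\Omega_M)$ tends to zero as $N\to\infty$ and then $u\to\infty$. By Theorem~\ref{static} and the convergence of $X^{u,u}$, the probability that $\osc h_0'>M\sqrt N$ is small in the same limit if $M$ is large. This proves~\eqref{claim}.
\end{proof}
\medskip

The proof of Proposition~\ref{operator} uses little about the dynamics. It needs a local Markov generator, the splitting in Lemma~\ref{reference}(b), and a Dirichlet form that controls nearest neighbour exchanges. It does not use attractiveness, which enters only when we pass to the stationary measure. Of the matrix product it uses monotonicity, the local comparison in Lemma~\ref{harnack}, and the fact that the limit does not depend on $q$.
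\medskip

Several questions remain. The analytic continuation gives no useful rate of convergence in the form presented here. It also relies on the measure $m$, which is adapted to the fluctuation scale only in the critical window. This is why Theorem~\ref{maxcurrent} is restricted to monotone kernels, although we expect it to hold for all of them. Finally, it would be interesting to control the boundary layers in Theorem~\ref{maxcurrent}(b), and to extend the result to the semi-infinite lattice studied in~\cite{GMZ}.

\begin{thebibliography}{99}

\bibitem{B} C.~Bahadoran. Hydrodynamics and hydrostatics for a class of asymmetric particle systems with open boundaries. \emph{Comm. Math. Phys.} 310 (2012), 1--24.

\bibitem{BLD} G.~Barraquand and P.~Le~Doussal. Steady state of the KPZ equation on an interval and Liouville quantum mechanics. \emph{Europhys. Lett.} 137 (2022), 61003.

\bibitem{BLD2} G.~Barraquand and P.~Le~Doussal. Stationary measures of the KPZ equation on an interval from Enaud--Derrida's matrix product ansatz representation. \emph{J. Phys. A} 56 (2023), 144003.

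\bibitem{BW} W.~Bryc and Y.~Wang. Limit fluctuations for density of asymmetric simple exclusion processes with open boundaries. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55 (2019), 2169--2194.

\bibitem{BWW} W.~Bryc, Y.~Wang and J.~Weso{\l}owski. From the asymmetric simple exclusion processes to the stationary measures of the KPZ fixed point on an interval. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 59 (2023), 2257--2284.

\bibitem{BZ} W.~Bryc and P.~Zatitskii. A two-line representation of stationary measure for open TASEP. \emph{Electron. J. Probab.} 29 (2024).

\bibitem{DEL} B.~Derrida, C.~Enaud and J.~L.~Lebowitz. The asymmetric exclusion process and Brownian excursions. \emph{J. Stat. Phys.} 115 (2004), 365--382.

\bibitem{DEHP} B.~Derrida, M.~R.~Evans, V.~Hakim and V.~Pasquier. Exact solution of a 1D asymmetric exclusion model using a matrix formulation. \emph{J. Phys. A} 26 (1993), 1493--1517.

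\bibitem{ED} C.~Enaud and B.~Derrida. Large deviation functional of the weakly asymmetric exclusion process. \emph{J. Stat. Phys.} 114 (2004), 537--562.

\bibitem{FLS} P.~A.~Ferrari, J.~L.~Lebowitz and E.~Speer. Blocking measures for asymmetric exclusion processes via coupling. \emph{Bernoulli} 7 (2001), 935--950.

\bibitem{GMZ} H.~Gonz\'alez Duhart, P.~M\"orters and J.~Zimmer. The semi-infinite asymmetric exclusion process: large deviations via matrix products. arXiv:1411.3270.

\bibitem{HKPS} J.~S.~Hager, J.~Krug, V.~Popkov and G.~M.~Sch\"utz. Minimal current phase and universal boundary layers in driven diffusive systems. \emph{Phys. Rev. E} 63 (2001), 056110.

\bibitem{HY} M.~Hegde and Z.~Yang. Large deviation principle for the stationary measures of open asymmetric simple exclusion processes. arXiv:2412.12026.

\bibitem{K} J.~Krug. Boundary-induced phase transitions in driven diffusive systems. \emph{Phys. Rev. Lett.} 67 (1991), 1882--1885.

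\bibitem{KM} J.~Krug and P.~Meakin. Universal finite-size effects in the rate of growth processes. \emph{J. Phys. A} 23 (1990), L987--L994.

\bibitem{LS} J.~L.~Lebowitz and H.~Spohn. A Gallavotti--Cohen-type symmetry in the large deviation functional for stochastic dynamics. \emph{J. Stat. Phys.} 95 (1999), 333--365.

\bibitem{L} T.~M.~Liggett. Ergodic theorems for the asymmetric simple exclusion process II. \emph{Ann. Probab.} 5 (1977), 795--801.

\bibitem{QS} J.~Quastel and S.~Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. \emph{J. Amer. Math. Soc.} 36 (2023), 251--289.

\bibitem{QV} J.~Quastel and B.~Valk\'o. $t^{1/3}$ superdiffusivity of finite-range asymmetric exclusion processes on $\Z$. \emph{Comm. Math. Phys.} 273 (2007), 379--394.

\bibitem{SS} D.~Schmid and A.~Sly. Mixing times for the TASEP on the circle. arXiv:2203.11896.

\bibitem{SY} D.~Schmid and Z.~Yang. Sharp approximations for the stationary measures of the open ASEP I, II, III. arXiv:2610.37639, 2610.37636, 2610.37620.

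\bibitem{Sep} T.~Sepp\"al\"ainen. Coupling the totally asymmetric simple exclusion process with a moving interface. \emph{Markov Process. Related Fields} 4 (1998), 593--628.

\bibitem{Set} S.~Sethuraman. An equivalence of $H_{-1}$ norms for the simple exclusion process. \emph{Ann. Probab.} 31 (2003), 35--62.

\bibitem{USW} M.~Uchiyama, T.~Sasamoto and M.~Wadati. Asymmetric simple exclusion process with open boundaries and Askey--Wilson polynomials. \emph{J. Phys. A} 37 (2004), 4985--5002.

\bibitem{V} S.~R.~S.~Varadhan. Self diffusion of a tagged particle in equilibrium for asymmetric mean zero random walk with simple exclusion. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 31 (1995), 273--285.

\end{thebibliography}

\end{document}
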